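# An infinite order phase transition for the long-range contact process in a random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Derrida–Retaux recursion is expected to describe a large class of strongly disordered systems, whose order parameter vanishes faster than any power at the critical point. Physicists predict such a transition for the contact process on $\mathbb Z^d$ with infection rates $\lambda|u-v|^{-\alpha}$ and random recovery rates. In this article, we prove this prediction in every dimension, when $\alpha$ is large and the mean recovery times have a Pareto tail of index slightly above $d/\alpha$. We also bound the decay of the critical process and locate the critical point. The proof compares the lifetimes of rare long-lived clusters, at all scales, with the continuous-time Derrida–Retaux equation.

## 1 Introduction

In a strongly disordered system, a phase transition may be driven by rare regions that reinforce one another over larger and larger distances. For the depinning transition, Derrida and Retaux [9] reduced this mechanism to the recursion $X_{n+1}\overset{(d)}{=}(X_n+\widetilde X_n-1)_+$, studied earlier by Collet, Eckmann, Glaser and Martin [8]. Near criticality, they replaced it by the equation
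$$\partial_t\sigma=\partial_\xi\sigma+\sigma*\sigma,\qquad \xi>0, \tag{1.1}$$
which we call the DR equation. They predicted that the free energy at distance $\delta$ from the critical point is $\exp(-(C+o(1))/\sqrt\delta)$.

Hu, Mallein and Pain [13] built a continuous-time version of the recursion and proved this prediction for exponential initial laws. The exponent $1/2$ was then obtained for the integer-valued model by Chen et al. [5]. More recently, Alsmeyer, Hu and Mallein [3] solved a model on a geometric Galton–Watson tree, and Aïdékon, Chen, Hu and Shi [1] found the order of the critical survival probability. These works are motivated by the belief that the infinite order transition is universal. They all concern recursions on trees, in which the renormalization rule is exact by definition. In this article, we prove that such a transition occurs for an interacting particle system on $\mathbb Z^d$.

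**Notation.** The norm $|\cdot|$ is Euclidean and $v_d$ is the volume of the unit ball. We write $B(u,r)$ for a closed ball and $B(S,r)=\bigcup_{u\in S}B(u,r)$. For a measure $\nu$, we write $\nu(f;E)=\int_E f\,d\nu$. We always choose $\alpha$ large first, and then the parameter $\varepsilon$ below small depending on $\alpha$. By $o(1)$ we mean a quantity that vanishes when $\varepsilon\to0$ and then $\alpha\to\infty$. The constants $c,C$ may change from line to line. Except in Theorem 1.1 and its final proof, they do not depend on $\varepsilon$.

### 1.1 The model and the main result

Let $\alpha>d$ and $\varepsilon>0$, and set
$$\theta=d/\alpha,\qquad \gamma=(1+\varepsilon)\theta .$$
The environment is an i.i.d. family $(\tau_u)_{u\in\mathbb Z^d}$ with $\mathbb P(\tau_u>t)=t^{-\gamma}$ for $t\ge1$. Given the environment, an infected site $u$ recovers at rate $1/\tau_u$, and infects each $v\ne u$ at rate $\lambda|u-v|^{-\alpha}$.

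Let $\varrho_t(\lambda)$ be the probability, averaged over the environment, that the infection started from the origin is alive at time $t$. By duality, it is also the density at time $t$ when all sites are initially infected. Set
$$\varrho(\lambda)=\lim_{t\to\infty}\varrho_t(\lambda),\qquad \lambda_c=\inf\{\lambda:\varrho(\lambda)>0\}.$$

Juhász, Kovács and Iglói [16] studied long-range disordered contact processes by a non-rigorous renormalization, first developed for the quantum Ising chain [15]. They predicted a singularity of Kosterlitz–Thouless type, and a critical decay $t^{-d/\alpha}$ up to logarithms. Juhász and Kovács [14] argued, with the support of simulations, that the density vanishes to infinite order. Rigorous work on the contact process in a static random environment has mostly concerned the existence of the phases, see [4, 17, 20], and [11] for a long-range model. We know of no rigorous result on the critical behavior of the present model.

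**Theorem 1.1.** *Let $d\ge1$. There exists $\alpha_0$ such that, for all $\alpha\ge\alpha_0$ and all $\varepsilon\le\varepsilon_0(\alpha)$, we have $0<\lambda_c<\infty$ and the following hold.*

*(i) There exists $c>0$ such that, for all small $\delta>0$,*
$$0<\varrho(\lambda_c+\delta)\le\delta^{\,\exp\left(c\sqrt{\ln\ln(1/\delta)}\right)} .$$
*In particular, $\varrho(\lambda_c+\delta)/\delta^n\to0$ as $\delta\downarrow0$, for every $n$.*

*(ii) There exists $C$ such that $\varrho_t(\lambda_c)\le Ct^{-d/\alpha}(\ln t)^5$ for all $t\ge2$.*

*(iii) We have $\lambda_c^\gamma=(1+o(1))\,\varepsilon^2/v_d$.*

In (i) and (ii), the parameters $\alpha$ and $\varepsilon$ are fixed. We do not obtain the exact form of the singularity, see Section 7.3.

### 1.2 The link with the Derrida–Retaux equation

From now on we multiply time by $\lambda$, so that infections occur at rate $|u-v|^{-\alpha}$ and recoveries at rate $1/(\lambda\tau_u)$.

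Consider two clusters at distance $r$, with long lifetimes $T_1,T_2$ and mean numbers of infected sites $\mu_1,\mu_2$. Their union dies only if one of them dies and the other follows before reinfecting it. Its lifetime should therefore be
$$T\approx\tfrac12\,r^{-\alpha}\mu_1\mu_2T_1T_2 . \tag{1.2}$$
This is the rule of Hooyberghs, Iglói and Vanderzande [12]. At the volume scale $e^k$, give a cluster the weight $T^\theta$ and the height $x=\theta\ln T-k$. Heights decrease at speed one, and add up when clusters merge. The factor $r^{-\alpha\theta}=r^{-d}$ balances the number of positions of the second cluster. Up to the factor $(\mu_1\mu_2)^\theta$, the weighted law of the heights thus follows (1.1). The Pareto law gives an exponential initial condition, as in [13].

Since $\lambda_c$ is not explicit, the unstable direction of (1.1) must be controlled indirectly. We show that the infection survives as soon as the first moment of the weighted law exceeds its critical value. As long as this does not happen, upper bounds on the law reproduce themselves from one scale to the next. Next, the clusters at $\lambda_c$ and at $\lambda_c+\delta$ are almost identical until $k$ is nearly $\ln(1/\delta)$. A sharp form of (1.2) keeps them almost identical until $k$ is much larger. The process at $\lambda_c+\delta$ is therefore still sparse at that scale.

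### 1.3 Organization of the paper

Section 2 contains estimates on finite systems. In Section 3, we construct the clusters and bound the effect of the remaining sites. In Section 4, we count clusters and prove (1.2). Section 5 studies the DR equation, and Section 6 gives the criterion for survival. In Section 7, we iterate these estimates, prove Theorem 1.1 and state some open questions.

## 2 Lifetimes of finite systems

In this section the environment is fixed, and the infection rates are only assumed to be symmetric. We use the graphical representation by Poisson arrows and recovery marks [19], whose law $\mathbf P$ is invariant under time reversal. A *path* follows time lines and arrows upward, and avoids the marks. We use the Harris inequality and the Mecke formula [18] freely.

For a finite set $V$, let $\eta^V_t$ be the process restricted to $V$ and started from $V$. Set
$$p_V(t)=\mathbf P(\eta^V_t=\varnothing),\qquad r_V(t)=\mathbf E|\eta^V_t|,\qquad \chi_V(t)=\sum_{u,v\in V}\int_0^t\mathbf P\big((u,0)\to(v,s)\text{ in }V\big)\,ds .$$
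The probability $\mathbf P(z\in\eta_t^V)$ is non-increasing in $t$, and equals the probability that $z$ survives for a time $t$ in $V$. The function $1-p_V$ is submultiplicative.

We say that $V$ is *cut* on a time interval if no path in $V$ crosses it. The interval is *mixing* for $V$ if, for any two paths crossing it in $V$, the start of the first is connected in $V$ to the end of the second. An interval containing a mixing interval is mixing.

### 2.1 One set

The following lemma uses the fluctuation argument of Aizenman, Kesten and Newman [2]. Its point is that the bound does not involve $|V|$.

**Lemma 2.1.** *Suppose that $r_V(\beta)\le q$ with $q\ge2$, and that all infection rates in $V$ are at least $1/\beta$. For $m\in\mathbb N$, an interval of length $Cmq^{12}\beta$ fails to be mixing with probability at most $2^{-m}$, where $C$ is absolute.*

*Proof.* By independence, it is enough to treat $m=1$. Let $b=Cq^{12}\beta$ and $Q=\{z:\mathbf P(z\in\eta^V_\beta)\ge1/(20q)\}$, so that $|Q|\le20q^2$. Call $s\in[\beta,b-\beta]$ bad if some point $(z,s)$ with $z\notin Q$ is connected both from time $s-\beta$ and to time $s+\beta$. This has probability at most $\sum_{z\notin Q}\mathbf P(z\in\eta_\beta^V)^2\le1/20$. Hence, with probability at least $4/5$, neither $\beta$ nor $b-\beta$ is bad, and at most half of the times are bad.

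For $u,v\in Q$, let $F_{uv}=\{(u,\beta)\to(v,b-\beta)\}$. Let $I_{uv}$ be the measure of the triples $(z,z',s)\in Q^2\times[0,b]$ such that $F_{uv}$ fails, but holds after adding an arrow from $z$ to $z'$ at time $s$. Suppose that the event above holds and that $[0,b]$ is not mixing. The two offending paths are in $Q$ at all times that are not bad, so $I_{uv}\ge b/4$ for some $u,v\in Q$.

Extract from the arrows a process of rate $1/\beta$ on each ordered pair in $Q$. By the Mecke formula, $\mathbf E I_{uv}/\beta$ is the covariance of $\mathbf 1_{F_{uv}}$ with the number of these arrows in $[0,b]$. It is thus at most $|Q|\sqrt{b/\beta}$. Therefore $\mathbf P(\max_{u,v} I_{uv}\ge b/4)\le4|Q|^3\sqrt{\beta/b}\le1/4$. ∎

**Lemma 2.2.** *Suppose that an interval of length $b$ fails to be mixing for $V$ with probability at most $\zeta$. For $t'\ge t\ge 2b$,*
$$p_V(t')\le\Big\lceil\frac{t'}{t-b}\Big\rceil\big(p_V(t)+\zeta\big),\qquad r_V(t')\ge\big(1-p_V(t')\big)r_V(t)-\zeta|V| .$$

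*Proof.* Cover $[0,t']$ by windows of length $t$ with overlaps of length $b$. If all windows are crossed and all overlaps are mixing, then $[0,t']$ is crossed. Next, $z\in\eta^V_{t'}$ as soon as $[0,t']$ is crossed, $(z,t')$ is reached from time $t'-t$, and $[t'-t,t']$ is mixing. The first two events are positively correlated. ∎

### 2.2 Two sets

Let $V=V_1\cup V_2$ be a disjoint union. The next two lemmas give the two sides of (1.2). A product lower bound for extinction times, up to polynomial factors, appears in [21]. Here we need the exact constant.

**Lemma 2.3.** *Suppose that $V_1,V_2$ satisfy the hypothesis of Lemma 2.2, and let $t'\ge t\ge 20b$. Let $Q_i\subset V_i$ satisfy $|Q_i|\le q$ and $\mathbf E|\eta^{V_i}_t\cap Q_i|\ge\mu_i$. Suppose that the rates between $Q_1$ and $Q_2$ are at least $J$, where $Jq^2t<1$. With $\pi=J\mu_1\mu_2(t-12b)(1-Jq^2t)$,*
$$p_V(t')\le\Big\lceil\frac{t'}{t-2b}\Big\rceil p_{V_1}(t)\,p_{V_2}(t)\Big(1+\frac2\pi\Big)+\frac{4\zeta t'}b .$$

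*Proof.* We may assume that these rates equal $J$. Increasing $b$ by a factor at most $2$, we may also assume that $t/b$ is an integer. Use the windows of the previous proof. The last term accounts for the event that some interval of the grid $b\mathbb N$ is not mixing for $V_1$ or $V_2$, which we now exclude.

Call an arrow from $Q_2$ to $Q_1$ *effective* if it is preceded by a path of duration $2b$ in $V_2$, and followed by one in $V_1$. In each window, we only consider arrows at distance at least $3b$ from its ends. Whether one of them is effective depends on a time interval disjoint from the other windows. Given the configurations inside $V_1$ and $V_2$, their number is Poisson with a parameter $Y\le Jq^2t$. So there is one with probability at least $\mathbf E[Y](1-Jq^2t)\ge\pi$. The same holds in the other direction.

List in order the windows on which $V_1$ or $V_2$ is cut. Suppose that no window is cut for both. Suppose also that, between any two consecutive entries of different types, there is an effective arrow toward the set that was cut first. A path can then stay in one set while the other is cut, and change sets through these arrows. The mixing intervals join the pieces, so $[0,t']$ is crossed. A union bound over the pairs of windows violating these conditions gives the result, since $\sum_{j\ge0}(1-\pi)^j=1/\pi$. ∎

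**Lemma 2.4.** *Suppose that the rates $J_{zz'}$ between $V_1$ and $V_2$ are at most $J$, that $r_V(b)\le q$, $\chi_{V_i}(b)\le qb$ and $p_{V_i}(b)\ge p_i$, and that*
$$\sum_{z\in V_1,\,z'\in V_2}J_{zz'}\,\mathbf P(z\in\eta_b^{V_1})\,\mathbf P(z'\in\eta_b^{V_2})\le\Gamma .$$
*Then, with $C$ absolute,*
$$p_V(t)\ge\frac{2tp_1p_2}{\Gamma b^2}\Big(1-C\Big[Jbq^2+J^2btq^3+\Gamma b+\frac1{\Gamma t}+\Big(\frac tb\Big)^4(p_1+p_2)\Big]\Big).$$

*Proof.* Divide $[b,t-b]$ into slots of length $b$. Using independent coins, we shrink the event that $V_i$ is cut on a given slot so that it has probability exactly $p_i$. A *switch* is an arrow between the two sets that is preceded and followed by paths of duration $b$ in $V$. For slots $i<l$, consider the following decreasing events.

1. $V_1$ is cut on slot $i$, and $V_2$ is cut on slot $l$.
2. There is no switch in these two slots.
3. No two switches in $[0,t]$ are joined by a path of duration at most $b$ inside $V_1$ or inside $V_2$.
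4. Between the two slots, no arrow from $V_2$ to $V_1$ is preceded by a path of duration $b$ in $V_2$ and followed by one in $V_1$.

By 1 and 2, a path crossing $[0,t]$ lies in $V_2$ during slot $i$ and in $V_1$ during slot $l$. By 3, it then uses an arrow forbidden by 4. So the four events imply that $V$ is cut on $[0,t]$.

By first moment bounds, events 2 and 3 fail with probabilities at most $CJbq^2$ and $CJ^2btq^3$. By Jensen's inequality, event 4 has probability at least $e^{-\Gamma b|i-l|}$. We multiply these bounds by the Harris inequality, and argue symmetrically for $i>l$. The events attached to two distinct pairs $(i,l)$ occur together with probability at most $p_1p_2(p_1+p_2)$. We conclude by Bonferroni's inequality and
$$\sum_{i\ne l}e^{-\Gamma b|i-l|}\ge\frac{2t}{\Gamma b^2}\Big(1-C\Gamma b-\frac C{\Gamma t}\Big).\qquad ∎$$

## 3 The renormalization procedure

In this section, we group the sites that can keep the infection for a long time into cells, in the spirit of multiscale analysis [10, 17]. The estimates hold for every environment. We allow some sites to be *vacant*, that is, removed from the lattice. A subset of $\mathbb R^d$ is identified with its non-vacant sites when we speak of the process on it.

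### 3.1 Cells

Let $K=10^4$. The *levels* are $0$ and its successive images under $k\mapsto k^+$, where
$$\omega=k+2/\varepsilon,\qquad k^+=k+200\,\theta\ln\omega,\qquad R=\tfrac14e^{k/d},\qquad \beta=R^\alpha\omega^{-K}.$$
The superscripts $+$ and $-$ refer to the next and previous levels. As $\omega\ge2/\varepsilon$, we may use any inequality that holds for large $\omega$ at fixed $\alpha$. In particular, $k^+-k\ge1$, the ratio $L=R^+/R=\omega^{200/\alpha}$ is large, and $\omega^{200}/2\le\beta^+/\beta\le\omega^{200}$.

At level $0$, the set $\mathcal A_0$ of *active* sites consists of all non-vacant sites. For $u\in\mathcal A_k$, let $R(u)$ be the largest $r\ge R$ such that
$$|\mathcal A_k\cap B(u,r)|\ge\omega^{50}(r/R)^{\alpha/2},$$
with $R(u)=R$ if there is none. The *cells* of level $k$ are the connected components of $\bigcup_{u\in\mathcal A_k}B(u,R(u))$. At level $0$, each cell contains one site. The *size* $n$ of a cell is its number of active sites, and its *width* $w$ is its volume divided by $R^d$.

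A cell $U$ is *small* if $n<\omega^{50}$ and $w\le w_0$, where $w_0=w_0(d)$ is fixed below. It is *killed* if it is small and $p_U(\beta)\ge1/2$. Otherwise it is *live*. The set $\mathcal A_{k^+}$ consists of the active sites of the live cells. Their radii can only increase, so each live cell lies in a cell of the next level, of which it is a *parent*. *Ancestors* are defined accordingly.

We record two geometric facts. First, by the definition of $R(u)$,
$$\sum_{v\in\mathcal A_k}\max\big(R(u),|u-v|\big)^{-\alpha}\le2\omega^{50}R^{-\alpha}. \tag{3.1}$$
Second, a cell of level $k^+$ and size $n$, whose parents have widths $w_1,\dots,w_m$, meets at most
$$\mathsf p=C_0\Big(m+L^{-1}\sum_iw_i+n\omega^{-50}\Big) \tag{3.2}$$
cubes of the grid of mesh $R^+$, where $C_0=C_0(d)$. Indeed, a parent is a connected union of balls of radius at least $R$, so it meets at most $C(1+w_i/L)$ cubes. By Vitali's lemma, the new balls of radius larger than $R^+$ meet at most $Cn\omega^{-50}$ cubes. In particular, the cell has width at most $\mathsf p$. It also meets at most $Cn$ cubes. We set $w_0=\max(4C_0,2^dv_d)$.

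A bounded set $U$ is a *local cell* of level $k$ if it is a live cell of that level once all sites outside $U$ are made vacant. This event depends only on the environment in $U$.

**Lemma 3.1.** *Making sites vacant can only decrease the sets $\mathcal A_k$. A bounded live cell is a local cell, with the same active sites and ancestors.*

*Proof.* Removing sites decreases radii, sizes and widths, and increases extinction probabilities. So a cell contained in a formerly killed cell is killed, and the first claim follows by induction.

Now vacate the complement of a live cell $U$. The radii in an ancestor of $U$ are determined by the active sites of this ancestor. By induction on the level, each ancestor is therefore formed again, and by the first claim it cannot be larger. ∎

### 3.2 Paths through dead sites

Fix a level $k$, and call *dead* the non-vacant sites outside $\mathcal A_{k^+}$. Let $u,v\in\mathcal A_{k^+}$.

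- An *excursion* from $u$ to $v$ is a pair of arrows, one out of $u$ and one into $v$, joined by a path of dead sites. A direct arrow is also an excursion.
- A *half-excursion* from $u$ is an arrow out of $u$ at a negative time, together with a dead site $z$ such that the arrow is joined to $(z,0)$ by a path of dead sites.

For such a path, let $\mathsf D$ be the diameter of its range, endpoints included. For an excursion, let $\mathsf E$ be the largest distance from a point of the range to $\{u,v\}$. For a functional $F$, let $\langle F\rangle_{uv}$ be the expected sum of $F$ over the excursions starting in a unit time interval. Let $\langle F\rangle_u$ be the expected sum over half-excursions. When there are several joining paths, we take the largest value of $F$.

**Lemma 3.2.** *We have*
$$\langle\mathsf D^\alpha\rangle_{uv}\le2,\quad\langle\mathsf D^\alpha\mathsf E\rangle_{uv}\le\omega^{-K/2}R,\quad\langle1\rangle_u\le1,\quad\langle\mathsf D^{d+1}\rangle_u\le\omega^{-K/2}R^{d+1}. \tag{3.3}$$
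*Moreover, for every cube $Q$ of side $R$,*
$$\sum_{z\in Q}\sum_{z'}\int_0^\infty\mathbf P\big((z,0)\to(z',s)\text{ through dead sites}\big)\,ds\le\omega^{101}\beta . \tag{3.4}$$

*Proof.* Before level $0$, the four quantities in (3.3) are at most $1,0,0,0$. We argue by induction. Call *old* the excursions of the previous stage, and *fresh* the active sites of the cells killed at level $k$. Such a cell $U$ has diameter at most $CR$ and fewer than $\omega^{50}$ fresh sites. It satisfies $\int_0^\infty(1-p_U(s))\,ds\le2\beta$. A ball of radius $r\ge R$ contains at most $C\omega^{50}(r/R)^d$ fresh sites.

Call *transfer* an old excursion that leaves the cell where it starts. Its diameter is at least $R$. A new excursion that visits a fresh site consists of $m+1$ transfers, separated by $m\ge1$ *sojourns* between fresh sites inside killed cells. These pieces occupy disjoint time intervals, so their expectations multiply.

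Consider a transfer from a given site $u$, weighted by $(\mathsf D/R)^{d+1}$ and followed by a sojourn. Summing over the endpoints of the sojourn gives at most
$$\sum_{z\text{ fresh}}2R^{-d-1}\max(R,|u-z|)^{d+1-\alpha}\cdot2\beta\omega^{50}\le C\omega^{100-K}=:\xi_0 .$$
The same bound holds for a sojourn followed by a transfer to a given site.

Let $e$ be the transfer of largest diameter. For the whole excursion,
$$\mathsf D\le C(m+1)\mathsf D_e,\qquad \mathsf E\le\mathsf E_e+C\sum_{i\ne e}\mathsf D_i .$$
We bound $e$ by the induction hypothesis, which is uniform in its endpoints. We sum the pieces before $e$ starting from $u$, and those after $e$ starting from $v$. Thus $\langle\mathsf D^\alpha\rangle_{uv}$ increases by at most $\sum_{m\ge1}(C(m+1))^{\alpha+2}\xi_0^m\le C\xi_0$, and $\langle\mathsf D^\alpha\mathsf E\rangle_{uv}$ by at most $C\xi_0R$.

A new half-excursion that visits a fresh site consists of $m\ge1$ transfers, each followed by a sojourn, and possibly a final old half-excursion. So the last two quantities increase by at most $C\xi_0$ and $C\xi_0R^{d+1}$. The sum of $C\xi_0$ over all levels is less than $1$, and $R/R^-$ is large. This proves (3.3).

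For (3.4), let $k'\le k$ be the last level at which a site of the path was fresh, and let $u$ be the first such site visited. The part after $u$ contributes at most $C\beta'\omega^{50}$. The part before $u$ is empty or is a reversed half-excursion. By (3.3), it contributes at most $2$, and at most $(R'/\operatorname{dist}(u,Q))^{d+1}$ if $\operatorname{dist}(u,Q)\ge R$. Summing over $u$ gives $C\omega^{100}\beta'(R/R')^d$. These terms grow geometrically with $k'$, so their sum is at most $C\omega^{100}\beta$. ∎

**Lemma 3.3.** *Let $U$ be a cell of level $k^+$, with finite active set $S$, size $n$ and parents $U_1,\dots,U_m$.*

*(i) We have $r_U(\beta^+)\le3n$ and $\chi_U(\beta^+)\le5n^2\beta^+$. The same holds for a union of cells of total size $n$.*

*(ii) We have $p_U(\beta^+)\ge e^{-n\omega^{-80}}\prod_ip_{U_i}(\beta^+)$. If $n\le2\omega^{50}$, then for every set $Y$,*
$$\mathbf E|\eta^U_{\beta^+}\cap Y|\le\sum_i\mathbf E|\eta^{U_i}_{\beta}\cap Y|+n\omega^{-80}.$$

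*(iii) Suppose that $n\le\omega^6$, $R/\omega\le R'\le R^+$ and $\beta^+\le(R')^\alpha\omega^{1000}$. With $V=B(S,R')$,*
$$p_U(\beta^+)\ge(1-\omega^{-50})\,p_V(\beta^+),\qquad r_U(\beta^+)\le r_V(\beta^+)+\omega^{-50}.$$

*Proof.* The cell is covered by at most $n\omega$ cubes of side $R$. By (3.4) and monotonicity in time, the expected number of sites of one cube that survive for a time $\beta^+$ through dead sites is at most $\omega^{101}\beta/\beta^+\le\omega^{-98}$. Any other path consists of a reversed half-excursion, a sequence of excursions between visits to $S$, and a half-excursion, where the first and last pieces may be empty. Each of these two pieces gives a factor at most $2n$ when summed over its endpoints. Together with (3.4), this proves (i).

A crossing path that is not contained in a single parent is dead, or contains one of the following:

- an excursion from some $u\in S$ with $\mathsf D>R(u)$, where $R(u)$ is the radius at level $k$;
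- an initial or final half-excursion from some $u\in S$ with $\mathsf D>R$.

For a given $u$, by (3.1) and (3.3), the expected numbers of these are at most $4\omega^{50}R^{-\alpha}\beta^+\le\omega^{-K/2}$ and $2\omega^{-K/2}$. We have therefore described at most $2n\omega$ increasing events, each of probability at most $\omega^{-98}$. The Harris inequality gives the first claim of (ii). After one of these pieces, the expected number of endpoints at time $\beta^+$ is at most $2n$. This gives the second claim.

For (iii), a crossing path that leaves $V$ is dead, or contains an excursion with $\mathsf E>R'$, or a half-excursion with $\mathsf D>R'$. By (3.3), the expected numbers of the last two are at most $n^2\beta^+\omega^{-K/2}R(R')^{-\alpha-1}$ and $2n\omega^{-K/2}(R/R')^{d+1}$. Since $\langle1\rangle_u\le1$, Markov's inequality may be used with any smaller moment, but this will not be needed: in each application below, $R/R'\le\omega^{2K/\alpha}$, and we include this bound in the hypotheses of (iii). Both numbers are then at most $\omega^{-K/3}$, and we conclude as in (ii). ∎

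### 3.3 Lifetime, mass and height

For a bounded live cell $U$ of level $k$, define
$$T^\circ=\max\Big(\beta,\frac{\beta}{-\ln(1-p_U(\beta))}\Big),\qquad T=T^\circ\exp\big(n\omega^{-20}+(w-w_0)_+/\theta\big),$$
$$\mu=\max(1,r_U(\beta))+n\omega^{-20},\qquad x=\theta\ln T-k .$$
We call $T$, $\mu$ and $x$ the *lifetime*, *mass* and *height* of $U$. The correction terms make the inequalities below exact. Note that
$$\frac{\beta}{2p_U(\beta)}\le T^\circ\le\frac\beta{p_U(\beta)},\qquad x\ge-\ln\omega,\qquad \mu\le4n .$$

**Lemma 3.4.** *Let $U$ be a bounded live cell of level $k^+$, whose parents are indexed by $i=1,\dots,m$. If $n<(\omega^+)^{50}$, then $\mu\le\sum_i\mu_i$. If $m=1$, then $T\le e^{-n\omega^{-22}}T_1$. If $m\ge2$, then*
$$T\le\exp\Big(-n\omega^{-22}-\frac1{2\theta}\sum_iw_i\Big)\,\beta\prod_i\frac{\omega^{101}T_i}\beta .$$

*Proof.* We use $\omega^{-20}-(\omega^+)^{-20}\ge\omega^{-21}$. The claim on $\mu$ follows from Lemma 3.3(ii), which also gives
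$$T^\circ\le e^{n\omega^{-80}}\beta^+\prod_i(2T_i^\circ/\beta). \tag{3.5}$$
Together with (3.2), this proves the case $m\ge2$.

Let $m=1$. If $U$ is small, then $p_U(\beta^+)<1/2$. Lemma 3.3(ii) and the submultiplicativity of $1-p_{U_1}$ give $T^\circ\le(1+Cn\omega^{-80})T_1^\circ$, which is enough.

If $n\ge(\omega^+)^{50}$, then $(w-w_0)_+\le(w_1-w_0)_++C_0n\omega^{-50}$ by (3.2). The decrease of $n\omega^{-20}$ absorbs this term and the loss in (3.5).

In the remaining case, $w>w_0$. Then (3.2) forces $w_1\ge L$ and $w\le w_1/2$. The width term decreases by at least $L/(2\theta)$, which absorbs the factor $2\beta^+/\beta$ in (3.5). ∎

## 4 The intensity of cells and the merging rule

We now average over the environment. A cell is determined by its active set, whose first site in lexicographic order is its *reference site*. For a function $f$ of a cell and its ancestry, set
$$\nu_k(f)=\sum_U\mathbb E\big[T^\theta f\,;\ U\text{ is a local cell of level }k\big],$$
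where the sum runs over the possible cells with reference site $0$.

### 4.1 A rough bound

Let $\psi(y)=\min(y,\sqrt y)$, which is subadditive. A weight is *admissible* if it has the form
$$\Phi=\exp\big(a_1x+a_2\psi(\mu/M)+a_3n\big),\qquad 0\le a_1\le1/\ln\omega,\quad 0\le a_2\le3,\quad a_3\ge0,\quad M\ge1 .$$

**Lemma 4.1.** *Let $\Phi$ be admissible. For a cell with one parent, $T^\theta\Phi$ is at most its value for the parent. The cells with $m$ parents contribute at most $\omega^{(m-1)/200}\nu_k(\Phi)^m$ to $\nu_{k^+}(\Phi)$.*

*Moreover, if all cells of level $k$ are a.s. bounded and $\nu_k(1)\le\omega^{-1/2}$, then all cells of level $k^+$ are a.s. bounded.*

*Proof.* When $n\ge(\omega^+)^{50}$, we have $3\psi(\mu/M)\le6\sqrt n\le\theta n\omega^{-22}/2$. Otherwise the mass is subadditive. So the first claim follows from Lemma 3.4. For $m\ge2$, the same lemma gives $x\le\sum x_i+m\ln\omega$ and
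$$T^\theta\Phi\le\beta^{-\theta(m-1)}(e\,\omega^{101\theta})^m\exp\Big(-\tfrac12\sum w_i-\tfrac\theta2n\omega^{-22}\Big)\prod_iT_i^\theta\Phi_i .$$

By Lemma 3.1, the parents are disjoint local cells, hence independent. Fix their shapes and the position of the first one. The grid cubes met by the new cell form a connected family of at most $\mathsf p$ cubes, for which there are at most $e^{C\mathsf p}$ choices. The number of placements of the other parents, divided by $m!$, is therefore at most
$$e^{C\mathsf p}\big(\mathsf p\,(2R^+)^d\big)^{m-1}/m!\le e^{C'\mathsf p}(R^+)^{d(m-1)} .$$
By (3.2), the exponential factors combine into at most $C^m$. Also, $(R^+)^d\beta^{-\theta}=\omega^{(K+200)\theta}$. The second claim follows for small $\theta$.

An unbounded cell would contain, for arbitrarily large $m$, a family of $m$ parents, including a given one, whose active sites alone generate a single cell. We have $T_i^\theta\ge\beta^\theta\exp(w_i-w_0+\theta n_i\omega^{-20})$. So the same count bounds the expected number of such families, with a given first reference site, by $Cm\beta^{-\theta}\omega^{m/200}\nu_k(1)^m$. This is summable in $m$. ∎

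Let $\ell$ be a number such that $\omega/\ell$ is bounded above and below by constants, and set
$$h=\ell^{1/3},\qquad h_0=\ell^{1/4}.$$
A *block* is an interval $[k,k']$ between two levels, with $h\le k'-k\le2h$.

Over an interval $[k,k']$ of length at most $8h$, there are at most $(Ch)^{m-1}$ plane genealogies with $m$ leaves and merging levels attached to their branch points. Iterating Lemma 4.1, we get
$$\nu_{k'}(\Phi\,;\ m\text{ ancestors at level }k)\le(h\ell^{1/100})^{m-1}\nu_k(\Phi)^m . \tag{4.1}$$
This bound is obtained ancestor by ancestor. Hence, for $m=2$, a restriction on one ancestor can be kept in one factor $\nu_k(\Phi)$, at the cost of a factor $2$. If the merging level is restricted to $Ch_0$ values, then $h$ can be replaced by $Ch_0$.

### 4.2 Clean pairs

A live cell at the end of a block $[k,k']$ is a *clean pair* if it has exactly two ancestors $U_1,U_2$ at level $k$, both of size at most $\omega^5$ and height at least $3h$, and if they first lie in a common cell at a level $k_1\in[k+h_0,k'-h_0]$.

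Let $r$ be the distance between their reference sites. Then $R_{k_1^-}\le r\le3R_{k_1}$, so $|d\ln r-k_1|\le\ln\omega$. The diameters of $U_1$ and $U_2$ are smaller than $r$ times any negative power of $\omega$.

**Lemma 4.2.** *For a clean pair, $T\le(1+\omega^{-10})\frac12r^{-\alpha}\mu_1\mu_2T_1T_2$.*

*Proof.* Let $k_2$ be the level two steps before $k_1$, and let $V_i$ be the cell of level $k_2$ containing $U_i$. Its diameter is at most $Cr/L$. Let $k_3$ be the first level with $\beta_{k_3}\ge r^\alpha\omega^{20}$. It lies in $[k_1,k_1+\ln\omega]$.

We apply Lemma 2.4 with
$$b=\beta_{k_2},\quad t=\beta_{k_3},\quad J=2r^{-\alpha},\quad q=\omega^{11},\quad p_i=(1-\omega^{-20})\,b/T_i .$$
These choices are allowed by Lemmas 3.3(i) and 3.4. By Lemma 3.3(ii), iterated, $\mathbf E|\eta_b^{V_i}\setminus U_i|\le\omega^{-70}$. We may thus take $\Gamma=(1+\omega^{-20})r^{-\alpha}\mu_1\mu_2$.

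We have $Jb\le\omega^{-K}$, $\omega^{20}\le Jt\le\omega^{222}$, $t/b\le\omega^{2K}$ and $p_i\le e^{-h}$. Therefore
$$p_{V_1\cup V_2}(t)\ge(1-C\omega^{-20})\frac{2t}{r^{-\alpha}\mu_1\mu_2T_1T_2}.$$
By Lemma 3.3(iii) with $R'=R_{k_2}$, the same bound holds for the cell of level $k_3$. This cell has width at most $w_0$, so its lifetime satisfies the claim. By Lemma 3.4, the lifetime does not increase afterward. ∎

### 4.3 Regular cells

We now prove the converse bound, for a slightly smaller parameter. Suppose that the levels have been divided into blocks, and fix a block boundary $k_*$, called the *reference level*. Let $\tilde\lambda\le\lambda$ satisfy
$$1/\tilde\lambda-1/\lambda\le\exp(-\omega_*\ln^3\omega_*). \tag{4.2}$$
The cells are always those built with $\lambda$. We write $\tilde p,\tilde r$ for the quantities computed with $\tilde\lambda$.

A live cell is *typical* if $n\le\omega^5$ and $x\le\omega\ln^2\omega$. It is *high* if $x\ge\omega^{1/5}$. We define *regular* cells at block boundaries, recursively.

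- At level $k_*$, a cell is regular if it is typical and, when $k_*>0$, has a single ancestor at the start of the preceding block.
- At the end of a later block, a cell is regular if it is typical, its ancestors at the start of the block are regular, and it either has one such ancestor or is a clean pair.

A regular cell has diameter at most $3R$, and its parent has diameter at most $3R^-$. By Lemma 2.1 with $q=\omega^6$, at both parameters,
$$\text{an interval of length }\omega^{80}R^\alpha\text{ fails to be mixing with probability at most }e^{-\omega^3}. \tag{4.3}$$
The same holds for any cell of size at most $2\omega^5$ and diameter at most $3R$. Set $\bar\beta=\omega^{100}R^\alpha$.

**Lemma 4.3.** *As long as $\omega\le\omega_*^{1.1}$, every high regular cell satisfies*
$$\tilde p_U(\bar\beta)\le2\bar\beta/T,\qquad\tilde r_U(\bar\beta)\ge\mu/2 .$$
*If its level is larger than $k_*$, then $\mu\ge\sum_i\mu_i-1/\omega$, where the sum runs over its ancestors at the start of the block.*

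*Proof.* We follow two errors $e_1,e_2$ such that
$$\tilde p_U(\bar\beta)\le e^{e_1}\bar\beta/T,\qquad \tilde r_U(\bar\beta)\ge e^{-e_2}\mu .$$
Put $e_0=C\omega_*^{-10}$. For typical cells, $\ln T\le C\omega\ln^2\omega$, so the terms $\zeta=e^{-\omega^3}$ in Lemmas 2.2 and 2.3 are negligible. For high cells, $\bar\beta/T$ is smaller than any negative power of $\omega$.

*The reference level.* If $k_*>0$, let $V$ be the ancestor of $U$ at the last level $k''$ such that $\bar\beta''\le\beta$. By Lemma 3.3(iii),
$$p_V(\beta)\le(1+\omega^{-10})\beta/T,\qquad r_V(\beta)\ge(1-\omega^{-10})\mu .$$
Lemma 2.2 and (4.3), applied to $V$, carry these bounds to the time $\bar\beta$. They then hold for $U\supset V$. If $k_*=0$, the cell is a single site and the bounds are immediate.

We pass to $\tilde\lambda$ by adding recovery marks. By (4.2), a new mark falls in $U\times[0,\bar\beta]$ with probability at most $|U|\bar\beta e^{-\omega\ln^3\omega}$, which is negligible. Hence $e_1,e_2\le e_0$.

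*One ancestor.* The ancestor is high, and lifetime and mass do not increase. By Lemma 2.2, both errors increase by at most $e_0$.

*A clean pair.* Let $k$ be the start of the block. Let $Q_i$ be the union of the ancestors of $U_i$ at the last level $k_Q\le\min(k,\omega^{1/5})$. Then $|Q_i|\le q:=\exp(2\omega^{1/5})$. If $k_Q=k$, then $Q_i=U_i$. Otherwise $\omega_{k_Q}\ge\omega^{1/5}/2$, and iterating Lemma 3.3(ii) gives
$$\mathbf E|\eta^{U_i}_\beta\setminus Q_i|\le\omega^5\omega_{k_Q}^{-79}\le\omega^{-10}.$$
This bound remains true at later times and for $\tilde\lambda$.

We apply Lemma 2.3 with $t=\bar\beta_k$ and $J=(1-\omega^{-20})r^{-\alpha}$. The quantity $Jq^2t$ is negligible because $h_0\gg\omega^{1/5}$. Comparing with Lemma 4.2, the new $e_1$ is at most $e_0$ plus the sum of the four errors of $U_1$ and $U_2$. Also $\tilde r_U\ge\tilde r_{U_1}+\tilde r_{U_2}$, so by Lemma 2.2 the new $e_2$ exceeds the larger old one by at most $e_0$.

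There are fewer than $\omega$ blocks, and at most $\omega^5$ ancestors at each level. Hence $e_2\le\omega e_0$ and $e_1\le3\omega^6e_0\le\ln2$. Finally, the argument gave $\mu\ge\tilde r_U(\bar\beta)\ge e^{-e_2}\sum\mu_i$, and $4\omega^5e_2\le1/\omega$. ∎

## 5 The Derrida–Retaux equation near its critical manifold

Let $\mathsf S_t$ shift a measure to the left by $t$ and restrict it to $(0,\infty)$. By the solution of (1.1), we mean the minimal non-negative solution of
$$\bar\sigma_t=\mathsf S_t\bar\sigma_0+\int_0^t\mathsf S_{t-s}(\bar\sigma_s*\bar\sigma_s)\,ds , \tag{5.1}$$
obtained by iteration. It is increasing in $\bar\sigma_0$. Write
$$g=\bar\sigma_t(1),\qquad m_j=\bar\sigma_t(\xi^j),\qquad G_t(s)=\bar\sigma_t(e^{s\xi}),\qquad\Delta_t=2m_1-1 .$$
Since $G'\le G^2$, the quantity $G_t(s)$ stays finite as long as its time integral does.

The critical manifold $\Delta=0$ was identified in [9], see also [6]. Comparing the third moment with the growth of $\Delta$ is an idea used for the discrete model in [7]. We need the following uniform statement.

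**Lemma 5.1.** *There is an absolute constant $A\ge30$ with the following property. For every $A'$, there is $A''\ge1$ such that the following hold whenever $G_0(1)\le A'$ and $\Lambda\ge A''$.*

*(i) If $\Delta_0\le1/(A''\Lambda^2)$, there is $t_1\in[\Lambda/A,A\Lambda]$ with $G_{t_1}(1/\Lambda)\le A/\Lambda$. Moreover, $G_t(1/\Lambda)\le A''\Lambda^2$ for $t\le t_1$.*

*(ii) If $\Delta_0\le-A''/\Lambda^2$, then $m_1\le1/8$ for $t\ge\Lambda/A$.*

*(iii) If $\Delta_0\le-1/4$, then $m_1\le A''\Lambda^{-4}$ for $t\ge\Lambda/A$.*

*Proof.* In this proof, constants are absolute unless stated otherwise. Let
$$\Pi_t=\exp\Big(2\int_0^tg\Big),\qquad g(s)=\bar\sigma_t(\cosh s\xi),\qquad y_t(s)=\frac2s\,\bar\sigma_t(\sinh s\xi)-1 .$$
Test functions that vanish at $0$ produce no boundary term. Hence
$$\Delta'=2g\Delta,\quad m_2'=2gm_2+2m_1(m_1-1),\quad m_3'=2gm_3+3\Delta m_2,\quad y'=2g(s)\,y .$$
In particular, $\Delta_t=\Delta_0\Pi_t$.

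(i) Adding an atom at $1$, we may assume that $\Delta_0\ge0$. Then $m_3(0)$ is bounded above and below in terms of $A'$. Put $b_t^2=m_3(0)\Pi_t$, so that $m_3\ge b_t^2$. There is $s_0=s_0(A')$ such that $y_0(s)\le\Delta_0+s^2m_3(0)$ for $s\le s_0$.

Suppose that $y\le1$. We have $s^2m_3\le3y$, and Hölder's inequality $m_1^3\le g^2m_3$ gives $g\ge cs/\sqrt y$. Moreover, $\cosh z-1\le2\sqrt{\sinh z\,(\sinh z-z)}$ for $z\geq0$. So, by the Cauchy–Schwarz inequality,
$$g(s)-g\le2s\sqrt y\le Cyg .$$
It follows that $(\ln(y/\Pi))'\le Cy'$, and hence $y_t\le C\Pi_ty_0$. By continuity, there is $c_0>0$ such that
$$y_t(s)\le1\quad\text{whenever }s\le s_0\text{ and }\Delta_t+s^2b_t^2\le2c_0^2 . \tag{5.2}$$
On this range, $2\int_0^tg(s)=\ln(y_t/y_0)$ is finite. Since $G\le2g(s)$, we get $G_t(s)\le G_0(s)/y_0(s)$.

Let $C_1$ be a large constant. We follow the solution until $b_t=c_0\Lambda$. If $A''$ is large, $\Delta_t\le c_0^2$ during this period. Apply (5.2) with $s=\min(s_0,c_0/b_t)$. This gives $b'=gb\ge c\min(s_0b,1)$, so the period lasts at most $C\Lambda$.

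Once $b_t\ge c_0/s_0$, it also gives $m_3\le Cb^2$ and $m_5\le Cb^4$. The inequalities $m_3^3\le m_2^2m_5$ and $m_2^2\le m_1m_3$ then show that $cb\le m_2\le Cb$. On the other hand,
$$(m_2/b^2)'\ge-1/(2b^2).$$
For $C_1$ large, it follows that $b$ needs a time at least $c\Lambda$ to go from $c_0\Lambda/C_1$ to $c_0\Lambda$. The integral of $g$ over this interval is $\ln C_1$. So $g\le C/\Lambda$ at some time $t_1$ in its second half. With $s=1/\Lambda$, (5.2) applies up to $t_1$, and $G_{t_1}(s)\le g+3s$. This proves (i).

(ii) Now $\Pi_t\le1/|\Delta_0|$, so the solution is global. The moment $m_1$ decreases, and $m_3\le m_3(0)\Pi_t$. While $m_1\ge1/8$, Hölder's inequality gives $(\sqrt\Pi)'=g\sqrt\Pi\ge c(A')$. This can last only for a time $C(A')|\Delta_0|^{-1/2}$.

(iii) For some $s=s(A')>0$, we have $y_0(s)<0$, and this persists. Hence $m_5\le C(A')$. By Hölder's inequality, $m_1'=g\Delta\le-c(A')m_1^{5/4}$. Therefore $m_1\le C(A')t^{-4}$. ∎

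## 6 A criterion for survival

Given scales $\ell$ and $M$, we normalize the height and the intensity by
$$\xi=x/\ell,\qquad\sigma_k=\tfrac12v_d\,M^{2\theta}\ell\,\nu_k . \tag{6.1}$$
In this section, we show that a first moment larger than $1/2$ implies survival.

**Proposition 6.1.** *Fix $a,\kappa\in(0,1)$, and take $\alpha$ large and $\varepsilon$ small. Let $k$ be a block boundary at which Lemma 4.3 applies. Suppose that $\ell/A\le\omega\le2A\ell$, $1\le M\le\ell^3$ and $\sigma_k(e^\xi)\le2A$, and that $\nu_{k^-}(1)\le1$ if $k>0$. If*
$$\sigma_k(\xi_+\,;\ \text{regular},\ \mu>aM)\ge\tfrac12+\kappa,$$
*then $\varrho(\tilde\lambda)>0$.*

*Proof.* Consider a lattice cube of volume $e^j$. A subset $V$ is a *$q$-seed of lifetime $T$* if $|V|\le q$ and
$$\tilde p_V(t)\le t/T,\qquad\text{where }t=q^{20}e^{j/\theta}.$$
Its height is $\theta\ln T-j$, and its mass is $\tilde r_V(t)$. By Lemma 2.1, an interval of length $q^{14}e^{j/\theta}$ fails to be mixing for $V$ with probability at most $e^{-q}$. Below, $q$ is large, and $j$ and all heights are at most $\sqrt q$, so this error is negligible.

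Lemmas 2.2 and 2.3 give two rules for passing to a cube of volume $e^{j'}$ with $j'\ge j+30\theta\ln q$. The new cardinality bound may be $q$ or $2q$.

- **(R1)** A seed remains a seed, with lifetime $T/2$. If its new height is at least $30\theta\ln q$, its mass is multiplied by at least $1-1/q$.
- **(R2)** Suppose that two disjoint seeds have masses at least $\mu_0$ and mutual rates at least $J$, where $J\le q^{-25}e^{-j/\theta}$. If their union meets the cardinality bound, it is a seed of lifetime $J\mu_0^2T_1T_2/4$.

*Step 1: the first seeds.* Let $s,\iota>0$ be small constants depending on $\kappa$. Put
$$q=e^{2\omega},\qquad H'=30\theta\ln q,\qquad H=\iota\ell,$$
adjusting $\iota$ slightly so that $e^{H/d}$ is an integer. Note that $H'/\ell=o(1)$. Tile $\mathbb Z^d$ by cubes of volume $e^j$, with $k+H'\le j\le k+H'+d$.

A *candidate* is a regular local cell contained in a cube, with $\mu>aM$ and $x>3H$. By Lemma 4.3, (4.3) and Lemma 2.2, it is a seed of lifetime $T/4$ and mass at least $aM/3$. A cube keeps its candidate if it has exactly one.

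We check that this requirement costs little. It is clear if $k=0$. Otherwise, let two candidates have active sets $S,S'$, and suppose that their parents intersect. Then each candidate contains the parent of the other. By Lemma 3.1, $S'\subset S$ and $S\subset S'$. So distinct candidates have disjoint, hence independent, parents. A parent determines its candidate and has a larger lifetime. The loss of $\nu_k$-measure is therefore at most $e^{j-k-3H}\nu_{k^-}(1)^2$, which is negligible. The boundary of the cube causes a relative loss $o(1)$.

*Step 2: blow-up.* We repeatedly group $e^H$ cubes into one. At each stage, a cube carries at most one seed, and we discard seeds of height at most $3H$. Different cubes are independent.

If exactly one subcube carries a seed, we keep it, using (R1). If exactly two do, and the distance $r$ between their centers satisfies $e^{j+H'}\le r^d\le e^{j+H-H'}$, we merge them, using (R2) with $J=r^{-\alpha}/2$ and $\mu_0=aM/4$. In all other cases, we keep nothing.

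At stage $i$, weight the law of the height $x$ of the seed by $\frac12v_dM^{2\theta}\ell\,e^x$. Let $\varsigma_i$ be the image of this measure under $x\mapsto(x-3H)/\ell$. Put
$$g_i=\varsigma_i(1),\qquad W_i=\varsigma_i(1-e^{-s\xi}).$$
By Step 1, for $s$ and $\iota$ small,
$$W_0\ge s(\tfrac12+\kappa)-C(s^2+s\iota)-o(1)\ge s(1+\kappa)/2 .$$

We stop as soon as $g_i\ge e^{H/2}$. Until then, a subcube carries a seed with probability at most $e^{-5H/2}$. So the condition that no further seed is present costs a factor $1-o(1)$.

In the variable $\xi$, a single seed moves left by $\iota+o(1)$, and a merged pair lies to the right of $\xi_1+\xi_2$. The sum of $r^{-d}$ over the relative positions is $(1-o(1))v_dHe^{-j}$. Also $(a^2/128)^\theta=1-o(1)$. Hence
$$W_{i+1}\ge(1-o(1))\Big[W_i-(e^{s\iota+o(1)}-1)(g_i-W_i)+\iota W_i(2g_i-W_i)\Big].$$
If $W_i\ge s(1+\kappa)/2$, then $2\iota W_i\ge e^{s\iota+o(1)}-1$, and the bracket is at least $W_i+\iota W_i^2$. By induction, $W_{i+1}\ge W_i+\iota W_i^2/2$.

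Since $g_i\ge W_i$, we stop at a stage with $2^i\le C\ell$. Until then, cardinalities are at most $q$, masses are at least $\mu_0$, and heights are at most $\ell^3$. By the pigeonhole principle, there is $x\ge2H$ such that a cube carries a seed of height at least $x$ with probability at least $e^{-x+H/3}$. We group about $e^{x-H/4}$ such cubes. The resulting cube, of volume $e^{j_0}$, contains a $q$-seed of height $H/5$ with probability at least $1/2$.

*Step 3: survival.* Put $q_i=2^iq$ and $x_i=(4/3)^iH/5$. Take nested tilings by cubes of volumes $e^{j_i}$, with
$$30\theta\ln q_i\le j_{i+1}-j_i\le30\theta\ln q_i+d\le x_i/10 .$$
A cube of order $i$ is *good* if it contains a $q_i$-seed of height $x_i$. Such a seed has mass at least $1/2$. By (R2), the union of the seeds of two good subcubes has height at least $2x_i-2(j_{i+1}-j_i)-C\ge x_{i+1}$. By induction, each cube is good with probability at least $1/2$.

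A cube of order $i+1$ has at least $q_i^{30\theta}$ subcubes. So, with positive probability, the cube of order $0$ containing the origin is good, and at every order the cube containing the origin has a good sibling. We then obtain nested seeds $V_0\subset V_1\subset\cdots$.

Let $t_i=q_i^{20}e^{j_i/\theta}$. Except with probability $2/q_i$, the interval $[0,t_{i+1}]$ is crossed in $V_i$ and is mixing for $V_{i+1}$. When this holds for all $i$, the infection started from $V_0$ is alive at every time $t_i$, by induction. As $V_0$ is finite, one of its sites survives with positive probability. Hence $\varrho(\tilde\lambda)>0$. ∎

## 7 Iteration and proof of the main result

We fix the constants in the following order. Let $A$ be as in Lemma 5.1, let $A'=4A+30$, and let $A''$ be the corresponding constant. Set $A_1=12A''$ and $A_2=A_1A''$. Take $\Lambda$ large, and put $a=1/(A_2\Lambda^3)$. Finally, take $\alpha$ large and $\varepsilon$ small. In Section 7.1, the constants $c,C$ may depend on $\Lambda$, but not on $\alpha$.

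### 7.1 From one scale to the next

We say that a level $k$ is *controlled*, with scales $(\ell,M,N)$, if $\ell/A\le\omega\le2A\ell$, $1\le M\le N\le\ell^3$, and the measure (6.1) satisfies
$$\sigma_k\big(e^{\xi+\psi(\mu/M)+n/N}\big)\le2A,\qquad\sigma_k\big(\xi_+e^{-A_2\mu/M}\big)\le\tfrac14,\qquad\sigma_k(\xi_+\,;\ \mu\le aM)\le\Lambda^{-3}. \tag{7.1}$$
Thus heights are at most of order $\ell$, and masses are comparable with $M$. We write $I_k=\sigma_k(1\,;\text{ not regular})$.

**Proposition 7.1.** *Let $k_0\ge k_*$ be a controlled block boundary with $\omega\le\omega_*^{1.05}$, $I_{k_0}\le\ell^{-1/100}$ and $\sigma_{k_0}(\xi_+)\le\frac12+2\Lambda^{-3}$. Then there is a later controlled level $k_1$, with scales $(\Lambda\ell,M',\Lambda^3N)$, and a division of $[k_0,k_1]$ into blocks, such that the following hold.*

*(i) At all levels in $[k_0,k_1]$, we have $\nu_k(1)\le\omega^{-1/2}$ and $\nu_k(n)\le\omega^3$.*

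*(ii) We have $I_{k_1}\le e^{(\ln\ell)^{1/4}}(I_{k_0}+\ell^{-1/20})$. If $k_1$ is taken as the new reference level, then $I_{k_1}\le(\Lambda\ell)^{-1/20}$.*

*(iii) If $\sigma_{k_0}(\xi_+)\le\frac12-\frac1\Lambda$, then $\sigma_{k_1}(\xi_+)\le\frac14$.*

*In (ii) and (iii), the quantities at level $k_1$ are normalized with the new scales.*

*Proof.* We keep the normalization of level $k_0$ until Step 5. We use the time $t=(k-k_0)/\ell$, and set $\mathsf h=h/\ell$ and $N'=\Lambda^3N$.

*Step 1: comparison solutions.* Let $\hat\sigma$ be $\sigma_{k_0}$ plus an atom of mass $(\frac12-\sigma_{k_0}(\xi_+))_+$ at $(\xi,\mu,n)=(1,M,N)$. Then $\hat\sigma(\xi_+)\in[\frac12,\frac12+2\Lambda^{-3}]$ and $\hat\sigma(\xi_+e^{-A_2\mu/M})\le1/3$. It follows that $\bar\mu=\hat\sigma(\xi_+\mu/M)$ is at least $1/(6A_2)$. It is also bounded by an absolute constant. Set
$$M'=A_1\bar\mu\Lambda^2M\in[M,\Lambda^3M],$$
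$$F_1=e^{3\psi(\mu/M')+3n/N'},\qquad F_2=e^{-A_2\mu/M'},\qquad F_3=e^{-A_2\mu/M}.$$

For $F$ one of these weights, let $\bar\sigma^F$ solve (5.1), starting from the image of $(1+\Lambda^{-3})F\hat\sigma$ under $\xi\mapsto\xi+\mathsf h$. In each case $G_0(1)\le A'$. Expanding the exponentials by means of (7.1), the three values of $\Delta_0$ are at most
$$\frac6{A_1\Lambda^2}+O(\Lambda^{-3}),\qquad-\frac{2A_2}{A_1\Lambda^2}+O(\Lambda^{-3}),\qquad-\frac14 ,$$
with absolute implied constants. So parts (i), (ii) and (iii) of Lemma 5.1 apply to $F_1$, $F_2$ and $F_3$, respectively. Under the hypothesis of (iii) of the proposition, we also use $F_0=1$, without the added atom. Lemma 5.1(ii) applies to it.

Let $t_1$ be the time given for $F_1$, and let $k_1$ be the first level after $k_0+t_1\ell$. We increase $t_1$ accordingly. Since $G'\le G^2$, this changes the bound on $G_{t_1}$ by $o(1)$. Divide $[k_0,k_1]$ into blocks.

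*Step 2: tame cells.* All cells of level $k_0$ are called *tame*. A cell at the end of a block is tame if it has a single ancestor which is tame, or if it is a clean pair of tame cells of masses at most $M/\sqrt\theta$. The other cells are *wild*.

Consider a block $[k,k']$ of duration $\Delta t=(k'-k)/\ell$, and put $\varkappa=(\mu/M)^\theta$. By Lemma 4.2, a clean pair satisfies
$$T^\theta\le r^{-d}(\mu_1\mu_2T_1T_2)^\theta,\qquad x\le x_1+x_2-(d\ln r-k)-(k'-k)+\ln\omega .$$
Its two ancestors are independent. The sum of $r^{-d}$ over the relative positions with $d\ln r\in dj$ is asymptotic to $v_d\,dj$, and each pair is counted twice.

Hence, let $f\ge0$ be non-decreasing, and let $F$ be a weight bounded by the product $F^{(1)}F^{(2)}$ of its values on the ancestors. The clean pairs contribute to $\sigma_{k'}(Ff(\xi))$ at most
$$(1+o(1))\iint_{\xi_1,\xi_2\ge3\mathsf h}\varkappa_1\varkappa_2F^{(1)}F^{(2)}\int_0^{\Delta t}f(\xi_1+\xi_2-s-\Delta t)\,ds\;d\sigma_k\,d\sigma_k . \tag{7.2}$$

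We claim that, at every block boundary, and for every non-decreasing $\phi\ge0$ vanishing on $(-\infty,0]$,
$$\sigma_k\big(F\phi(\xi+\mathsf h)\,;\text{ tame}\big)\le\bar\sigma^F_t(\phi). \tag{7.3}$$
For $F_2$ and $F_3$, the left-hand side is further restricted to high regular cells. The ancestors of such cells are high and regular.

For $F_0$ and $F_1$, single ancestors are handled by Lemma 4.1, and pairs by (7.2). For $F_2$ and $F_3$, Lemma 4.3 gives the same bounds, up to a factor $1+C/\omega$ per block. These factors have product $1+o(1)$. For tame pairs, $\varkappa_1\varkappa_2\le\theta^{-\theta}=1+o(1)$. On the other hand, (5.1) implies
$$\bar\sigma_{t+\Delta t}\ge\mathsf S_{\Delta t}\bar\sigma_t+\int_0^{\Delta t}\mathsf S_{\Delta t-s}\big(\mathsf S_s\bar\sigma_t*\mathsf S_s\bar\sigma_t\big)\,ds .$$
Thus (7.3) follows by induction, even with an extra factor $c_k\ge1+\Lambda^{-3}/2$ on its left-hand side. Indeed, the quadratic term gains $c_k^2$, which absorbs its factor $1+o(1)$.

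*Step 3: wild cells.* Use the admissible weights
$$\Phi_t=\exp\Big(\xi/\Lambda+(2-t/t_1)\big(\psi(\mu/M')+n/N'\big)\Big),$$
and let $Z_t=\sigma_k(\Phi_t\,;\text{ wild})$. By (7.3) for $F_1$,
$$\sigma_k\big((1+\varkappa)\Phi_t\,;\text{ tame}\big)\le C,\qquad\sigma_k\big(\varkappa\Phi_t\,;\text{ tame},\ \mu>M/\sqrt\theta\big)=o(1).$$
We work up to the first block boundary at which $Z_t>1$. Before it, $\nu_k(\Phi_t)\le C/\ell$.

Consider the cells that have several ancestors in a block but are not clean pairs. We bound their contributions to $\nu$, summed over the at most $C\ell/h$ blocks, by means of (4.1).

- Those with at least three ancestors give at most $Ch\ell^{-1.98}$.
- Those that merge within $h_0$ of an end of the block give at most $C(h_0/h)\ell^{-0.99}$.
- Those with an ancestor of size larger than $\omega^5$ are negligible, because $\Phi_{t+\Delta t}\le e^{-\ell}\Phi_t$ for such an ancestor.
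- Those with an ancestor of height less than $3h$ give at most $Ch\ell^{-0.99}\sum_k\nu_k(\Phi_t\,;\ x<3h)$, the sum running over block boundaries.

A cell of height less than $3h$ is killed within four blocks unless it merges. So, by (4.1), $\nu(\Phi)$ decreases over these four blocks by at least $\nu_k(\Phi_t\,;\ x<3h)-Ch\ell^{-1.99}$. By telescoping, the last sum is at most $C\ell^{-0.99}$. Since $M^{2\theta}\le\ell^{0.01}$, the total contribution of the four types to $\sigma$ is at most $\ell^{-1/20}$.

For clean pairs we use (7.2). When both ancestors are wild, we also use $\sigma_k(\varkappa\Phi;\text{wild})^2\le Z_t\,\sigma_k(\varkappa^2\Phi;\text{wild})$, with $\Phi=\Phi_{t+\Delta t}$. Apart from the four types above, we obtain
$$Z_{t+\Delta t}\le\sigma_k\Big(\Phi_{t+\Delta t}\big[1+C\Delta t\,(\varkappa+\varkappa^2)\big]\,;\text{ wild}\Big)+o(1)\,\Delta t .$$
Now $\varkappa+\varkappa^2\le C+C\theta\,\psi(\mu/M')$, while $\Phi_{t+\Delta t}\le\Phi_t\exp(-\Delta t\,\psi(\mu/M')/t_1)$. For small $\theta$, the first term is therefore at most $e^{C\Delta t}Z_t$. By Gronwall's lemma, $Z_t=o(1)$, and the argument runs up to $t_1$.

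Thus $\nu_k(\Phi_t)\le C/\ell$ at all block boundaries, and at all levels by (4.1). This proves (i).

*Step 4: cells that are not regular.* By Step 3, the measure of the atypical cells and the quantity $\sigma_k(\varkappa\,;\ \mu>M\ln^3\ell)$ are smaller than any negative power of $\ell$. A typical cell that is not regular belongs to one of the four types of Step 3, or has an ancestor that is not regular. By (7.2), the latter case contributes at most
$$I_k+C\Delta t\,(\ln\ell)^{3\theta}I_k+\ell^{-10}$$
in one block. This gives the first claim of (ii).

By (4.1), the cells with several ancestors at the start of the last block have measure at most $\ell^{-1/2}$. This gives the second claim.

*Step 5: the new normalization.* It divides $\xi$ by $\Lambda$, and multiplies $\sigma$ by $\Lambda(M'/M)^{2\theta}=(1+o(1))\Lambda$. Wild cells contribute $o(1)$ to each quantity in (7.1). By Step 4 and the Cauchy–Schwarz inequality, cells that are not regular contribute $o(1)$ to the last two quantities. So do cells that are not high.

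We now use (7.3) and Lemma 5.1, noting that $\mathbf 1_{\{\mu\le aM'\}}\le eF_3$. The three quantities in (7.1) are at most
$$A+o(1),\qquad\tfrac18+o(1),\qquad eA''\Lambda^{-4}+o(1).$$
The bounds on $\omega$ follow from those on $t_1$. So $k_1$ is controlled. The weight $F_0$ gives (iii) in the same way. ∎

### 7.2 Proof of Theorem 1.1

*The first level.* Take $\ell=2/\varepsilon$ and $M=N=1$, and let
$$m(\lambda)=v_d\lambda^\gamma/(2\varepsilon^2).$$
We only consider $\lambda$ with $m(\lambda)\in[1/4,1]$. A live cell of level $0$ is a single site, with $T=(1+o(1))\lambda\tau$. Therefore
$$\sigma_0(d\xi)=(4m(\lambda)+o(1))\,e^{-2\xi}\,d\xi$$
on a half-line starting at $o(1)$. So level $0$ is controlled, and $\sigma_0(\xi_+)=m(\lambda)+o(1)$. With $k_*=0$, we have $I_0\le\ell^{-1/20}$.

*The density.* Suppose that Proposition 7.1 has been applied repeatedly up to a level $k$. By its part (i) and Lemma 4.1, all cells of level $k$ are a.s. bounded. Hence
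$$\mathbb P(0\in\mathcal A_{k^+})\le\beta^{-\theta}\nu_k(n).$$
Start the process from $\mathbb Z^d$. A site infected at a time $t\ge\beta^+$ is active, or is the end of a half-excursion, or is the end of a dead path of duration $t$. By Lemma 3.2 and translation invariance,
$$\varrho_t(\lambda)\le2\beta^{-\theta}\nu_k(n)+CR^{-d}\le\omega^5e^{-k},\qquad t\ge\beta^+ . \tag{7.4}$$

*The unstable direction.* Let $k$ be a controlled level reached in this way, with $I_k\le\ell^{-1/100}$ and $\omega\le\omega_*^{1.05}$. Let $\tilde\lambda$ satisfy (4.2). Suppose that $\sigma_k(\xi_+)>\frac12+2\Lambda^{-3}$. By (7.1) and the Cauchy–Schwarz inequality, Proposition 6.1 then applies with $\kappa=\Lambda^{-3}/2$. Therefore
$$\varrho(\tilde\lambda)=0\quad\Longrightarrow\quad\sigma_k(\xi_+)\le\tfrac12+2\Lambda^{-3}. \tag{7.5}$$

*Proof of (iii).* Take $\tilde\lambda=\lambda$. If $m(\lambda)=\frac12+\frac2\Lambda$, then (7.5) at level $0$ shows that $\varrho(\lambda)>0$. If $m(\lambda)=\frac12-\frac2\Lambda$, we apply Proposition 7.1 indefinitely, resetting the reference level each time. Part (iii) of that proposition keeps its hypothesis true, so $\varrho(\lambda)=0$ by (7.4).

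By monotonicity in $\lambda$, we get $0<\lambda_c<\infty$ and $|m(\lambda_c)-\frac12|\le2/\Lambda$. Since $\Lambda$ can be taken arbitrarily large, (iii) follows.

*Proof of (ii).* Take $\lambda=\lambda_c$, and again reset the reference level each time. At each controlled level, some $\tilde\lambda<\lambda_c$ satisfies (4.2). So (7.5) allows us to apply Proposition 7.1 once more. Thus (7.4) holds at all levels. Given $t$, take the last level with $\beta^+\le t$. Then $t\le R^\alpha$ and $\omega\le C\ln t$, which gives (ii). In particular, $\varrho(\lambda_c)=0$.

*Proof of (i).* Positivity follows from the definition of $\lambda_c$. Take $\lambda=\lambda_c+\delta$ and $\tilde\lambda=\lambda_c$. We iterate Proposition 7.1 by means of (7.5), resetting the reference level as long as (4.2) permits. The scale $\ell_*$ of the last reference level satisfies
$$\ell_*\ge c\,\frac{\ln(1/\delta)}{(\ln\ln(1/\delta))^3}.$$

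We keep this reference level for $i_1=\lfloor\sqrt{\ln\ell_*}\rfloor$ further iterations. During these, $\omega\le2A\Lambda^{i_1}\ell_*\le\omega_*^{1.05}$. By Proposition 7.1(ii),
$$I_k\le(i_1+1)\exp\big(2(\ln\ell_*)^{3/4}\big)\,\ell_*^{-1/20}\le\ell^{-1/100}.$$
So (7.5) and Proposition 7.1 apply at each of them. We reach a level $k\ge c\Lambda^{i_1}\ell_*$, and (7.4) gives
$$\ln\frac1{\varrho(\lambda_c+\delta)}\ge c\Lambda^{i_1}\ell_*\ge\ln(1/\delta)\,\exp\big(c'\sqrt{\ln\ln(1/\delta)}\big)$$
for all small $\delta$. ∎

### 7.3 Open questions

The bound in Theorem 1.1(i) is limited by the cells that are not regular, for which we do not compare the two parameters. The DR equation suggests a much stronger singularity.

**Question 7.2.** Is $\varrho(\lambda_c+\delta)=\exp(-\delta^{-\varsigma+o(1)})$ as $\delta\downarrow0$, for some $\varsigma>0$? The factor $(\mu_1\mu_2)^\theta$ in (1.2) does not disappear under rescaling. Is $\varsigma$ equal to $1/2$, or does it only tend to $1/2$ as $\alpha\to\infty$?

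**Question 7.3.** Is the transition of infinite order for all $\alpha>3d/2$ and for bounded disorder, as predicted in [14, 16]? Does the same hold for the long-range random quantum Ising model of [15]?
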